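\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\vo}{{\mathfrak v}}
\newcommand{\z}{{\mathfrak z}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\mean}{\operatorname*{mean}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}

\begin{document}

\title{Lipschitz horizontal submanifolds of Carnot manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Lipschitz horizontal submanifold of a smooth distribution
is smooth on a dense open set, provided that no two isotropic planes of its
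dimension meet in a hyperplane. The same holds for every exterior
differential system. The result is optimal: we construct Carnot groups
satisfying the hypothesis in which the singular set can contain any closed
nowhere dense set. It follows that, in a wide range of dimensions, the
maximal horizontal subgroups of the tangent groups of a generic Carnot
manifold do not integrate even to Lipschitz submanifolds.
\end{abstract}

\maketitle

\section{Introduction}

The tangent planes of a horizontal submanifold of a Carnot manifold are
isotropic for the bracket, so they define horizontal subgroups of the
tangent groups. Kaplan, Levstein, Saal and Tiraboschi \cite{KLST} used this
to give an infinitesimal classification of the Lagrangian submanifolds of
groups of Heisenberg type. This article is about the way back, from planes
to submanifolds.

Write
$$n=\text{rank of the distribution},\qquad m=\text{its corank},$$
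and let $k\geq2$ be the dimension of the submanifold. Counting parameters,
one expects isotropic $k$-planes when $n-k\geq m(k-1)/2$; see \cite{BGH}.
Gromov showed that a generic distribution has plenty of horizontal
$k$-submanifolds when $n-k\geq mk$, and no smooth ones when $n-k<m(k-1)$
\cite{G}\cite{Pa}. So there is a long interval in which the planes exist
but do not integrate.

The obstruction lies in jets of high order. It says nothing about Lipschitz
submanifolds, which are the natural ones in the metric geometry of Carnot
manifolds. What is known about these comes from the first order condition
of isotropy. That condition survives for Sobolev sets in Heisenberg groups
\cite{MMM}, and it yields Frobenius' theorem for integral currents when
$k=n$ \cite{AM}\cite{AMS}; see also \cite{AMM}. To go further one needs a
regularity theorem.

Call an isotropic $k$-plane \emph{elliptic} if no other isotropic $k$-plane
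at the same point meets it in a hyperplane. Elliptic planes are maximal.
Our main result, Theorem \ref{main}, implies the following.

\medskip
\noindent\emph{If all isotropic $k$-planes of a smooth distribution are
elliptic, then every Lipschitz horizontal $k$-submanifold is $C^\infty$ on
a dense open subset.}
\medskip

There is no assumption on the step or on the size of the Lipschitz
constant, and the theorem holds for arbitrary exterior differential
systems. In analytic terms, it applies to all first order systems that are
affine in the minors of the gradient and have no rank-one connections.

For general first order systems the statement is false. Connected elliptic
manifolds of $2\times2$ matrices do give smooth solutions \cite{Sv}, but
there are elliptic systems whose Lipschitz solutions are nowhere $C^1$
\cite{MS}; see also \cite{Ki}\cite{KMSX}. The usual positive results need
compactness of approximate solutions, as in the theory of compensated
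compactness (see \cite{LP}). In our setting compactness can fail. We look
instead at the points where the gradient is almost as large as possible.

Singular points were known to occur for exterior systems: the
Lawson--Osserman cone is a coassociative Lipschitz graph \cite{LO}\cite{HL}.
We show that the singular set can be as large as the theorem allows.

\medskip
\noindent\emph{For each $k\geq2$ there is a 2-step Carnot group whose
isotropic $k$-planes are all elliptic, and in which the singular set of a
Lipschitz horizontal $k$-submanifold can contain any prescribed closed
nowhere dense set. In particular it can have positive measure.}
\medskip

The theorem also carries Gromov's obstruction over to the Lipschitz
category when
\begin{equation}\label{range}
n-k+1\ \leq\ m\Big(\frac k2-\frac1{k+1}\Big).
\end{equation}
The values of $n-k$ for which $k$ is the expected top dimension of a
horizontal subgroup run from $m(k-1)/2$ to $mk/2$. For large $m$,
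(\ref{range}) covers the fraction $1-2/(k+1)$ of them. We do not settle the
rest of the interval $n-k<m(k-1)$, where non-elliptic planes may occur.

Section 2 contains the algebra and Section 3 the regularity theorem.
Section 4 applies it to generic distributions and to Lagrangians. The
singular examples are built in the last section.

\section{Isotropic and elliptic planes}

Let $H$ be a smooth distribution on a manifold $M$, given locally as the
kernel of an $\R^m$-valued 1-form $\theta$ of rank $m$. Its \emph{bracket}
at $p$ is $\omega_p=-d\theta|_{H_p}$. A plane $U\subset H_p$ is
\emph{isotropic} if $\omega_p|_U=0$.

A \emph{Lipschitz $k$-submanifold} is a subset that is locally, in suitable
smooth coordinates, the graph of a Lipschitz map defined on an open set of
$\R^k$. It is \emph{horizontal} if almost all its tangent planes lie in
$H$. Since $d$ commutes with Lipschitz pullbacks, almost all of them are
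then isotropic.

More generally, let $\cI$ be a finite family of smooth forms of positive
degree on $M$. A $k$-plane on which they vanish is an \emph{integral
element}. It is \emph{elliptic} if no other integral $k$-element at the
same point meets it in dimension $k-1$. An \emph{elliptic Lipschitz
integral manifold} is a Lipschitz $k$-submanifold almost all of whose
tangent planes lie in a closed subset of the Grassmann bundle consisting of
elliptic integral elements. For a distribution we take locally
$\cI=\{\theta,d\theta\}$. If all isotropic $k$-planes are elliptic, then so
is every Lipschitz horizontal $k$-submanifold.

\begin{lemma}\label{count}
If (\ref{range}) holds, the brackets $\Lambda^2\R^n\to\R^m$ that have a
non-elliptic isotropic $k$-plane form a closed semialgebraic set of
positive codimension.
\end{lemma}
\begin{proof}
There is such a plane if and only if there is a flag $E'\subset E$, of
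dimensions $k-1$ and $k+1$, with $\omega(E',E)=0$. These flags form a
compact manifold of dimension $(k+1)(n-k+1)-4$. Each imposes
$m(k-1)(k+2)/2$ independent linear conditions on $\omega$. By
(\ref{range}), the second number exceeds the first.
\end{proof}

\begin{lemma}\label{kron}
Let $\xi_1,\dots,\xi_k$ be a basis of $(\R^k)^*$. The map
$$(w_1,\dots,w_{k-1})\mapsto
\Big(\sum_l w_l\wedge\xi_l,\ \sum_l w_l\wedge\xi_{l+1}\Big)$$
is an isomorphism from $(k-1)$-tuples of covectors onto pairs of 2-forms.
\end{lemma}
\begin{proof}
Both spaces have dimension $k(k-1)$. On the kernel, Cartan's lemma gives
$w_l=\sum_{j<k}a_{lj}\xi_j=\sum_{j<k}b_{lj}\xi_{j+1}$ with $a$ and $b$
symmetric. The first column of $a$ is zero, hence so is $w_1$. Then the
first column of $b$ is zero. That is the second column of $a$, so $w_2=0$,
and so on.
\end{proof}

Take $m/2$ copies of this system and apply the implicit function theorem.
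One finds that, for $m$ even and $n-k\geq m(k-1)/2$, isotropic $k$-planes
exist for a non-empty open set of brackets.

Recall that $H$ is \emph{fat} if $\zeta\circ\omega_p$ is non-degenerate for
all $p$ and all non-zero $\zeta\in(\R^m)^*$. Groups of Heisenberg type are
fat. An isotropic plane of dimension $n/2$ is called \emph{Lagrangian}.

\begin{lemma}\label{fat}
If $H$ is fat and $m\geq2$, every Lagrangian plane $U$ is elliptic.
\end{lemma}
\begin{proof}
Suppose that $v\in H_p\setminus U$ commutes with a hyperplane of $U$. The
map $\zeta\mapsto\zeta\circ\omega_p(v,\cdot)|_U$ takes values in a line, so
it vanishes at some $\zeta\neq0$. Then $U+\R v$ is isotropic for the
symplectic form $\zeta\circ\omega_p$, which is impossible.
\end{proof}

\section{Regularity}

\begin{theorem}\label{main}
Every elliptic Lipschitz integral manifold of $\cI$ is $C^\infty$ on a
dense open subset.
\end{theorem}

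Write a piece of the manifold as the graph of $f$ over a ball
$B\subset\R^k$. It is enough to find a ball in $B$ on which $f$ is smooth.
The vanishing of the forms is a system
$$\Phi(x,f,Df)=0,$$
where $\Phi(p,A)$ is an affine combination of the minors of $A$, with
coefficients smooth in $p$. Expand
$$\Phi(p,A+E)=\Phi(p,A)+\cL E+\cQ(E).$$
Here $\cL$ is linear, $\cQ$ is a linear combination of minors of order at
least two, and both depend smoothly on $(p,A)$.

After shrinking $B$, the pair $((x,f(x)),Df(x))$ lies for almost every $x$
in a compact set $\cK$ of elliptic integral elements. Since $\cQ$ vanishes
on matrices of rank one, ellipticity gives
\begin{equation}\label{ell}
|\cL(v\otimes\zeta)|\geq c|v||\zeta|\qquad\text{for }(p,A)\in\cK,
\end{equation}
with $c>0$ uniform. We also use that each minor of order at least two of a
bounded gradient $Dw$ has the form
\begin{equation}\label{div}
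\nabla w^i\cdot F=\operatorname{div}(w^iF),\qquad
\operatorname{div}F=0,\quad |F|\leq C|Dw|,
\end{equation}
where $C$ depends only on the dimensions and on $\|Dw\|_\infty$.

Matrices carry the Hilbert--Schmidt norm. Put $L=\|Df\|_{L^\infty(B)}$ and
$$A(x,r)=\mean_{B(x,r)}Df,\qquad
b(x,r)=\frac1r\ \min_{\ell\ \rm affine}\ \sup_{B(x,r)}|f-\ell|.$$
Then $b\leq L$. If $\ell$ attains the minimum, the divergence theorem gives
\begin{equation}\label{slope}
|A(x,r')-D\ell|\leq Cb(x,r)\qquad (r/2\leq r'\leq r).
\end{equation}
Moreover,
\begin{equation}\label{slack}
\mean_{B(x,r)}|Df-A(x,r)|^2\leq L^2-|A(x,r)|^2 .
\end{equation}
Thus gradients of almost maximal size oscillate little. This principle is
familiar from the work of Preiss on differentiability \cite{Pr} and of
Kirchheim on differential inclusions \cite{Ki}. The difficulty is to show
that almost maximality persists at all smaller scales.

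\begin{lemma}\label{three}
There are $\tau\in(0,1/48]$ and $\epsilon>0$ with the following property.
If $B(x,r)\subset B$, $r\leq\epsilon$ and $|A(x,r)|^2>L^2-\epsilon$, then
\begin{equation}\label{eqthree}
b(x,\tau r)\leq\tau^{1/2}\max\Big\{b(x,r),\
\sup_{y\in B(x,\tau r)}b(y,\tau^2r),\ \sqrt r\Big\}.
\end{equation}
\end{lemma}
\begin{proof}
Fix $\tau$ and suppose that the assertion fails for $\epsilon=1/j$ at
$B(x_j,r_j)$. Let $\mu_j$ be the maximum in (\ref{eqthree}), let $\ell_j$
attain $b(x_j,r_j)$, and set
$$w_j(y)=\frac{(f-\ell_j)(x_j+r_jy)}{\mu_jr_j},\qquad E_j=\mu_jDw_j
\qquad(|y|<1).$$
Then $|w_j|\leq1$. By (\ref{slack}) and the Lipschitz bound,
$b(x_j,r_j)\to0$. By (\ref{slope}) and (\ref{slack}), the $E_j$ are
uniformly bounded and tend to $0$ in $L^2$. Along a subsequence,
$((x_j,f(x_j)),D\ell_j)$ converges to a point of $\cK$, and $w_j$ converges
weakly$^*$ to some $w$.

Freeze the coefficients at $x_j$ and divide the equation by
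$\mu_j\geq\sqrt{r_j}$. This gives
$$\cL_jDw_j+{\rm const}_j=-\mu_j^{-1}\cQ_j(E_j)+O(\sqrt{r_j}).$$
By (\ref{div}), $\mu_j^{-1}\cQ_j(E_j)$ is the divergence of a field bounded
by $C|w_j||E_j|$, so it tends to zero as a distribution. Hence $\cL Dw$ is
constant, and $\operatorname{div}(\cL^t\cL Dw)=0$. By (\ref{ell}), this
system is strongly elliptic. Therefore $|D^2w|\leq C$ on $B(0,1/2)$, with
$C$ independent of $\tau$.

Let $\chi$ be a radial mollifier supported in $B(0,\tau^2)$. It reproduces
affine maps, so the second term in $\mu_j$ gives
$|w_j-\chi*w_j|\leq2\tau^2$ on $B(0,\tau)$. On that ball $\chi*w_j$
converges uniformly to $\chi*w$, which is within $C\tau^2$ of an affine
map. Thus $b(x_j,\tau r_j)\leq C\tau\mu_j$ for large $j$. This is a
contradiction if $\tau$ was chosen with $C\tau<\tau^{1/2}$.
\end{proof}

Call $B(x,r)$ \emph{good} if $|A(x,r)|^2>L^2-\epsilon$, and \emph{bad}
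otherwise. A \emph{rescaling} of $f$ is a map $R^{-1}f(x_0+R\,\cdot)$ with
$R\leq\epsilon$. For a rescaling, (\ref{eqthree}) holds on all good balls
of radius at most $1$.

The right side of (\ref{eqthree}) involves a smaller scale as well as a
larger one. We therefore use it as a maximum principle.

\begin{lemma}\label{barrier}
Consider a rescaling defined on $B(x,3)$. Let $r>0$ and
$h(y)=2r+|y-x|^2$. Suppose that every ball $B(y,\rho)$ with
$h(y)\leq\rho\leq1$ is good. Then, for $|y-x|\leq2$ and
$0<\rho\leq\rho_0\leq1$,
\begin{align}
b(y,\rho)&\leq K\big(\rho+h(y)/\rho\big)^{1/4},\label{decay}\\
|A(y,\rho)-A(y,\rho_0)|&\leq
CK\big(\rho_0^{1/4}+(h(y)/\rho)^{1/4}\big),\label{drift}
\end{align}
where $K=\tau^{-1/4}\max(1,L)$.
\end{lemma}
\begin{proof}
Put $g(y,\rho)=\rho+h(y)/\rho$, and let $\Theta$ be the supremum of
$b/(Kg^{1/4})$ over $|y-x|\leq2$, $\rho\leq1$. It is finite because $r>0$.
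Suppose that $\Theta>1$, and pick $(y,\rho)$ at which the ratio exceeds
$\max(1,\Theta/2)$.

Since $b\leq L$, we have $g(y,\rho)<\tau$. So $|y-x|<\tau$ and
$h(y)\leq\rho/\tau\leq1$, and the ball $B(y,\rho/\tau)$ is good. For
$|y'-y|<\rho$ we have $h(y')\leq2h(y)+2\rho^2$. Hence
$$g(y,\rho/\tau),\qquad g(y',\tau\rho),\qquad (\rho/\tau)^2$$
are all at most $3g(y,\rho)/\tau$. Applying (\ref{eqthree}) to
$B(y,\rho/\tau)$, we get
$$b(y,\rho)\leq(3\tau)^{1/4}\,\Theta Kg(y,\rho)^{1/4}
\leq\tfrac12\Theta Kg(y,\rho)^{1/4},$$
a contradiction. This proves (\ref{decay}). Summing (\ref{slope}) over
dyadic scales gives (\ref{drift}).
\end{proof}

Next comes a Liouville theorem for gradients of maximal size.

\begin{lemma}\label{liouville}
Let $(p,A)\in\cK$. Let $w$ be a Lipschitz map on $\R^k$ with
$\Phi(p,A+Dw)=0$ and $|A+Dw|\leq|A|$ almost everywhere. Suppose that
$$\Big|\mean_{B(y,t)}Dw\Big|\leq Ct^{-1/4}\qquad\text{for all }y,t.$$
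Then $w$ is constant.
\end{lemma}
\begin{proof}
We have
\begin{equation}\label{convex}
|Dw|^2\leq-2\langle A,Dw\rangle .
\end{equation}
So $e(t)=\sup_y\mean_{B(y,t)}|Dw|^2$ is at most $Ct^{-1/4}$. For a Schwartz
kernel $J$, write $J_t=t^{-k}J(\cdot/t)$. Then
$|J_t*F|\leq C\sup_y\mean_{B(y,t)}|F|$.

Choose $\varphi$ whose Fourier transform is smooth, compactly supported and
equal to $1$ on the unit ball. Put $P(t)=\|\varphi_t*Dw\|_\infty$. Choose
also a Schwartz function $\psi\geq0$, at least $1$ on the unit ball, whose
Fourier transform is supported in the unit ball. Convolve (\ref{convex})
with $\psi_t=\psi_t*\varphi_t$. We obtain
\begin{equation}\label{eP}
e(t)\leq CP(t),\qquad P(t)\leq C\sqrt{e(t)}\leq Ct^{-1/8}.
\end{equation}

By (\ref{ell}), the map $v\mapsto\cL(v\otimes\zeta)$ has a left inverse
depending smoothly on $\zeta\neq0$. The Fourier transform of
$\varphi_1-\varphi_2$ is supported in an annulus. So there is a
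matrix-valued Schwartz kernel $J$ with
\begin{equation}\label{LP}
(\varphi_t-\varphi_{2t})*Dw=J_t*\cL Dw=-J_t*\cQ(Dw).
\end{equation}
In particular $|P(t)-P(2t)|\leq Ce(t)$. Let $\sigma$ be a negative power of
$2$. Summing over the dyadic scales between $\sigma t$ and $t$, and using
(\ref{eP}), we find $P(\sigma t)\leq C_\sigma P(t)$.

Now split $w=\varphi_{\sigma t}*w+w'$. By Minkowski's inequality, the
quadratic mean of $w'$ on any ball of radius $t$ is at most
$C\sigma t\sqrt{e(t)}$. Write each minor in (\ref{LP}) as in (\ref{div}):
$$J_t*(\nabla w^i\cdot F)=J_t*\big(\nabla(\varphi_{\sigma t}*w^i)\cdot F\big)
+\sum_l(\partial_lJ_t)*(w'^{\,i}F_l).$$
The first term is at most $CP(\sigma t)\sqrt{e(t)}$, and the second is at
most $C\sigma e(t)$. Therefore
$$P(t)-P(2t)\leq\big(C_\sigma\sqrt{P(t)}+C\sigma\big)P(t).$$
Taking $\sigma$ small and then $t_0$ large, we get
$P(2t)\geq2^{-1/16}P(t)$ for $t\geq t_0$. This is compatible with
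(\ref{eP}) only if $P(t_0)=0$. Then $e(t_0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose Lebesgue points of $Df$ at which the data lie in $\cK$ and converge
to some $(p,A)\in\cK$ with $|A|=L$. Rescale about them by sufficiently
small factors tending to zero. We get rescalings $f_j$ with
$$Df_j\to A\quad\text{in }L^1(B(0,5)).$$
We claim that, for some $j$, all balls of radius at most $1$ centered in
$B(0,3/2)$ are good for $f_j$.

Suppose not. Let $t_j$ be the supremum of the radii $\rho\leq1$ of bad
balls centered in $B(0,3)$. Then $t_j\to0$. Start from a bad ball $B(x,r)$
centered in $B(0,3/2)$. Whenever there is a bad ball $B(y,\rho)$ with
$2r+|y-x|^2\leq\rho\leq1$, replace $B(x,r)$ by it. At each step the radius
at least doubles, and the center moves by at most the square root of the
new radius. So, for large $j$, the radii stay below $t_j$ and the center
moves by at most $4\sqrt{t_j}$ in all. The process stops at a bad ball
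$B(x_j,r_j)$, with $|x_j|<2$ and $r_j\to0$, to which Lemma \ref{barrier}
applies.

A subsequence of
$$g_j(y)=r_j^{-1}\big(f_j(x_j+r_jy)-f_j(x_j)\big)$$
converges locally uniformly to a map $g$ on $\R^k$ with $|Dg|\leq L=|A|$.
Minors are weakly continuous, so $\Phi(p,Dg)=0$. Apply (\ref{drift}) at the
point $x_j+r_jy$ with $\rho=r_jt$. Let first $j\to\infty$ and then
$\rho_0\to0$. The result is
$$\Big|\mean_{B(y,t)}Dg-A\Big|\leq Ct^{-1/4}.$$
By Lemma \ref{liouville}, $Dg=A$. But $B(x_j,r_j)$ is bad, so the mean of
$Dg$ over $B(0,1)$ has square norm at most $L^2-\epsilon$. This proves the
claim.

For this $j$, Lemma \ref{barrier} applies to all $x\in B(0,1/2)$ and all
$r>0$. Hence $b(x,\rho)\leq K\rho^{1/4}$, and by Campanato's criterion $f$
is $C^{1,1/4}$ on some ball. Let $\cL$ be the linearization at its center.
Then $f$ solves
$$\operatorname{div}\big(\cL^t\,\Phi(x,f,Df)\big)=0.$$
By (\ref{ell}) and the continuity of $Df$, this system satisfies the
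Legendre--Hadamard condition near the center. The Schauder estimates for
systems in divergence form \cite[Ch.~5]{GM}, applied to difference
quotients, show that $f$ is $C^\infty$ there.
\end{proof}

\section{Generic distributions and Lagrangians}

\begin{theorem}\label{generic}
Let $n-k<m(k-1)$. A $C^\infty$-generic distribution of rank $n$ and corank
$m$ has no elliptic Lipschitz horizontal $k$-submanifold. If (\ref{range})
holds, there is a dense open subset of $M$ that meets no Lipschitz
horizontal $k$-submanifold at all.
\end{theorem}
\begin{proof}
We recall Gromov's count. If a smooth graph is horizontal, the $r$-jet of
the pullback of $\theta$ vanishes. For each $(r+1)$-jet of a graph, these
are $km\binom{k+r}{k}$ independent linear conditions on the $r$-jet of
$\theta$. The $(r+1)$-jets of graphs through a point depend on at most
$(n+m-k)\binom{k+r+1}{k}$ parameters. Since $km>n+m-k$, the difference
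exceeds $\dim M$ for large $r$. By Thom's transversality theorem, a generic
distribution has no germ of smooth horizontal $k$-submanifold. The first
assertion now follows from Theorem \ref{main}.

The bracket at a point can be prescribed freely through the 1-jet of the
distribution. By Lemma \ref{count} and transversality, the points carrying
a non-elliptic isotropic $k$-plane generically form a closed nowhere dense
set. Outside it, every Lipschitz horizontal $k$-submanifold is elliptic.
\end{proof}

Lemma \ref{fat} and Theorem \ref{main} give:

\begin{corollary}\label{corfat}
In a fat distribution of corank $m\geq2$, every Lipschitz horizontal
submanifold of dimension $n/2$ is smooth on a dense open subset.
\end{corollary}

This covers all Carnot manifolds whose tangent groups are of Heisenberg
type with $m\geq2$. In the groups themselves, complex analysis gives more,
and turns the infinitesimal classification of \cite{KLST} into an actual
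one.

\begin{proposition}
In a group of Heisenberg type with $m\geq3$, a connected Lipschitz
horizontal submanifold of dimension $n/2$ is an open subset of a left coset
of a Lagrangian subgroup.
\end{proposition}
\begin{proof}
Let $J_1,\dots,J_m$ be the Clifford generators, acting on the first layer
$\vo$. Every Lagrangian plane is invariant under $I=J_1J_2$ and $I'=J_1J_3$
\cite[\S4]{KLST}. These are anticommuting complex structures.

Along a horizontal path, the central displacement in the group is quadratic
in the length. So a small piece of the submanifold projects
bi-Lipschitzly onto a set $S\subset\vo$, almost all of whose tangent planes
are complex for $I$. Harvey and Shiffman \cite{HS} proved that a closed
locally rectifiable current of bidimension $(d,d)$, whose support has zero
$(2d+1)$-dimensional measure, is a holomorphic chain. Hence $S$ is a
complex analytic set for $I$.

On its regular part, the second fundamental form $h$ is complex bilinear
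for both $I$ and $I'$. Then $II'h(a,b)=h(Ia,I'b)=I'Ih(a,b)$, so $h=0$. Thus
each irreducible component of $S$ is open in an affine subspace. By
invariance of domain, $S$ coincides locally with one of them. The
horizontal lifts of an affine Lagrangian subspace are left cosets.
\end{proof}

\section{Singular submanifolds explicitly}

\begin{theorem}\label{sharp}
For each $k\geq2$ there is a 2-step Carnot group $G$, all of whose
isotropic $k$-planes are elliptic, with the following property. For every
closed nowhere dense set $\Sigma\subset\R^k$ there is a Lipschitz
horizontal graph over $\R^k$ in $G$ which is not $C^1$ at any point over
$\Sigma$.
\end{theorem}

We will construct a compactly supported deformation of a horizontal plane.
At each step we make the map exactly horizontal on half of the remaining
volume, and confine the errors to the gaps, as in Alberti's Lusin-type
theorem \cite{A}. The errors are then absorbed by unused commuting factors
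of the group. This device goes back to the filling inequalities for central
products; see \cite{Y}.

\medskip
\centerline{\bf Covers}
\medskip

Let $\Omega\subset\R^k$ be open and bounded, let
$\rho=\dist(\cdot,\R^k\setminus\Omega)$, and let $0<\sigma\leq1/100$. A
\emph{$\sigma$-cover} is a maximal disjoint family of balls
$B_j=B(s_j,r_j)$ with $r_j=\sigma\rho(s_j)$.

The balls $3B_j$ cover $\Omega$. If $10B_j$ meets $10B_{j'}$, then
$r_j/r_{j'}\leq11/9$. So each $10B_j$ meets at most $N$ of the balls
$10B_{j'}$, itself included, where $N$ depends only on $k$. We can
therefore use $N$ colors in such a way that the balls $10B_j$ of each color
are disjoint.

\medskip
\centerline{\bf The group}
\medskip

Let $I=I_0\sqcup I_1\sqcup\dots\sqcup I_N$, where $|I_0|=kN^2+N$ and the
other sets have $kN+N$ elements. For an even number $q$, put
$$\z=\R^q\otimes\R^q,\qquad
\vo=X\oplus W\oplus\bigoplus_{i\in I}(\R^q\oplus\R^q),$$
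with $X=\R^k$ and $W=(\R^{k-1})^{q^2/2}$. Write the elements of $\vo$ as
$a=(\xi,w,(y_i,t_i)_i)$. View $\z$ as a space of matrices, so that column
$b$ of $y_i\otimes t_i$ is $t_{ib}\,y_i$.

Divide the entries of each column into pairs, and attach one copy of
$\R^{k-1}\subset W$ to each pair. Let $\beta_1(w,\xi)\in\z$ have, in each
pair, the entries $\sum_l w_l\xi_l$ and $\sum_l w_l\xi_{l+1}$, formed with
the attached copy. Define
$$\beta(a,a')=\beta_1(w,\xi')+\sum_iy_i\otimes t_i',\qquad
\omega_0(a,a')=\beta(a,a')-\beta(a',a).$$
A linear map $T:\R^k\to\vo$ \emph{touches} column $b$ if one of its
components $t_{ib}$, or one of its $W$-components attached to that column,
is non-zero. The form $T^*\omega_0$ vanishes in the untouched columns.

We have $m=q^2$ and $n-k=m(k-1)/2+2q|I|$. Fix $q$ so large that
(\ref{range}) holds. By Lemma \ref{count}, for every $\eta\in(0,1]$ there
is a surjective bracket $\omega$ with $|\omega-\omega_0|\leq\eta$ whose
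isotropic $k$-planes are all elliptic. Let $G=\vo\times\z$, with
$$(a,z)(a',z')=\big(a+a',z+z'+\tfrac12\omega(a,a')\big),\qquad
\theta=dz-\tfrac12\omega(a,da).$$
Since $|\omega(a,a')|\leq4|a||a'|$, the gauge $\max(|a|,|z|^{1/2})$ defines
a left-invariant metric $d$.

From now on $C$ denotes constants depending only on $k$ and $q$. We will
choose a large number $R$ and then small numbers $\tau,\ell,\kappa,\eta$,
in this order.

\medskip
\centerline{\bf Rough solutions}
\medskip

We look for graphs over $x\in\R^k$ with $\xi=\kappa x$. Give the
coordinates of $x$ the weights $R^{k-1},\dots,R,1$, in each of the $k$
cyclic orders. This defines $k$ Euclidean norms.

When one of them is in use, we work in orthonormal coordinates
$s=(s_1,\hat s)$, listed by decreasing weight. Then $x=\Lambda s$, with
$\Lambda$ invertible and of operator norm at most $1$. The \emph{next} norm
in the cycle is
$$|s|'=|(R^{1-k}s_1,R\hat s)|.$$

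A \emph{rough solution} for a given norm is a bounded open set $\Omega$,
together with a map $u:\R^k\to G$, such that:
\begin{enumerate}
\item[(a)] $u$ is continuous at each point outside $\Omega$;
\item[(b)] $d(u(s),u(s'))\leq\rho(s)$ if $s\in\Omega$ and
$|s-s'|\leq\rho(s)/2$;
\item[(c)] $|\xi(u(s))-\kappa\Lambda s|\leq\rho(s)$ for $s\in\Omega$.
\end{enumerate}
We write $O(\rho^j)$ for smooth functions or forms on $\Omega$ whose
derivatives of each order $i$ are bounded by $C_i\rho^{j-i}$.

\begin{lemma}\label{model}
Given a rough solution, there is a smooth map $U=(a,z):\Omega\to G$ such
that
\begin{enumerate}
\item $\xi=\kappa\Lambda s$, \ $Da=O(1)$, \ and $d(U,u)\leq C\rho$;
\item $U^*\theta=(\kappa+\eta)\,O(\rho)$;
\item at each point, $Da$ touches at most $N^2$ columns, and at least
$kN^2$ of the pairs $(y_i,t_i)$ have zero differential.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a $\frac1{100}$-cover, and write $u(s_j)=(a_j,z_j)$. For each $j$, and
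each scalar coordinate $\alpha$ of $G$ other than those of $X$, choose a
concentric closed shell in $4B_j\setminus3B_j$. We require their widths and
mutual distances to be at least $r_j/C$. Let $\chi_j^\alpha=O(1)$ be a
cutoff equal to $1$ inside the shell and to $0$ outside it. Put
$\psi_j^\alpha=\chi_j^\alpha/\sum_{j'}\chi_{j'}^\alpha$.

Define $\xi=\kappa\Lambda s$ and, for the other coordinates,
$$a^\alpha=\sum_j\psi_j^\alpha a_j^\alpha,\qquad
z^\gamma=\sum_j\psi_j^\gamma Z_j^\gamma,$$
where
$$Z_j=z_j+\tfrac12\omega(a_j,a)-\tfrac12\beta(a-a_j,a-a_j).$$
By (b) and (c), we have $a-a_j=O(\rho)$ on $4B_j$, and
$Z_j-Z_{j'}=O(\rho^2)$ on $4B_j\cap4B_{j'}$. This gives (1) for $(a,z)$.
Also
$$dZ_j-\tfrac12\omega(a,da)=-\beta(a-a_j,da)+\eta\,O(\rho).$$
The $\beta_1$-term on the right is $\kappa\,O(\rho)$. So the pullback of
$\theta$ is $e+(\kappa+\eta)\,O(\rho)$, where
$$e^\gamma=\sum_jZ_j^\gamma\,d\psi_j^\gamma-
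\sum_{j,i}\psi_j^\gamma\big((y_i-y_i(a_j))\otimes dt_i\big)^\gamma=O(\rho).$$

Call a coordinate \emph{active} on a set if the set meets one of its
shells. Inactive coordinates of $a$ are locally constant there. Call column
$b$ active if some $t_{ib}$, some attached $W$-coordinate, or some entry of
$z$ in that column is active. The column $e_b=\sum_le_{bl}\,ds_l$ of $e$
vanishes where $b$ is inactive.

Take a second cover $\{B'_\nu\}$, with centers $s^\nu$ and a smaller
$\sigma\geq1/C$, such that each $10B'_\nu$ meets at most $N$ shells. Let
$\{\chi_\nu\}$ be a partition of unity supported in the balls $4B'_\nu$.
Let $\chi'_\nu$ equal $1$ on $4B'_\nu$ and be supported in $5B'_\nu$. Take
all these functions to be $O(1)$.

Suppose that $B'_\nu$ has color $c$. For each column $b$ active on
$10B'_\nu$, and each $l\leq k$, choose a different index $i\in I_c$ such
that all coordinates of $(y_i,t_i)$ are inactive on $10B'_\nu$. The size of
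$I_c$ allows this. On $10B'_\nu$ set
$$\tilde y_i=\chi_\nu e_{bl},\qquad
\tilde t_{ib}=\chi'_\nu\,(s_l-s^\nu_l).$$
With all other components zero, this defines a map
$\tilde a=O(\rho)$ from $\Omega$ to $\vo$. It satisfies
$$\beta(\tilde a,d\tilde a)=e,\qquad \omega_0(\tilde a,da)=0.$$

Put $U=(a,z)\cdot(\tilde a,-\frac12\beta(\tilde a,\tilde a))$. The
multiplication changes the pullback of $\theta$ by
$$-\beta(\tilde a,d\tilde a)-\omega_0(\tilde a,da)+\eta\,O(\rho).$$
This proves (2), and (1) is preserved. A point lies in at most $N$ balls
$10B'_\nu$, and only the columns active on these can be touched. The pairs
in $I_0$ were not modified, and at most $N$ of them are active at the
point. This proves (3).
\end{proof}

\begin{lemma}\label{step}
The constants can be chosen so that the following holds. For every rough
solution $(\Omega,u)$ there are disjoint compact convex sets
$D_j\subset\Omega$, locally finite in $\Omega$ and of total volume
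$|\Omega|/2$, and a map $u'$, such that:
\begin{enumerate}
\item $(\Omega',u')$ is a rough solution for the next norm, where
$\Omega'=\Omega\setminus\bigcup D_j$;
\item $u'=u$ outside $\Omega$;
\item on each $D_j$, the $\vo$-component of $u'$ is affine with
$\xi=\kappa x$, and its linear part has isotropic image and norm at most
$C$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{The sets $D_j$.} Take an $\ell$-cover. Move each center $s_j$ in turn
along the first axis, by at most $r_j/2$, to a point $c_j$. Since each ball
has fewer than $N$ neighbors, we can arrange that
\begin{equation}\label{sep}
|c_{j,1}-c_{j',1}|\geq r_j/C
\quad\text{if } j\neq j' \text{ and } 10B_j \text{ meets } 10B_{j'}.
\end{equation}
The Voronoi cells $V_j\subset5B_j$ of the points $c_j$ tile $\Omega$. Put
$$\Psi_j(y)=\big(\tfrac12(y_1+c_{j,1}),\ \hat y\big),\qquad
D_j=\Psi_j(V_j)\subset 6B_j.$$

Along a line parallel to the first axis, the first coordinate of the
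nearest center is non-decreasing. So the $\Psi_j$ form a strictly
increasing map with jumps on each interval in which the line meets
$\Omega$, and they move points by much less than $\rho$. Filling in the
jumps and inverting, we get a continuous map $\phi:\Omega\to\Omega$. It
equals $\Psi_j^{-1}$ on $D_j$, and $|\phi(s)-s|\leq C\ell\rho(s)$.

In a gap, $\phi(s)$ is the point of the bisector of two neighboring centers
that has last coordinates $\hat s$. By (\ref{sep}), $\phi$ is locally
$C$-Lipschitz, and
\begin{equation}\label{gap}
|\phi(s)-\phi(s')|\leq C|\hat s-\hat s'|
\quad\text{if the segment } [s,s'] \text{ lies in }\Omega'.
\end{equation}
On $D_j$ we have $c_{j,1}=2s_1-\phi(s)_1$. So (\ref{sep}) also shows that
$\dist(D_j,D_{j'})\geq r_j/C$ for $j\neq j'$. The total volume of the $D_j$
is $|\Omega|/2$.

\emph{The planes.} Let $U=(a,z)$ be given by Lemma \ref{model}.
Differentiating (2) of that lemma gives
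$|Da(c_j)^*\omega_0|\leq C(\kappa+\eta)$. Replace the $X$-component of
$Da(c_j)$ by $\kappa\Lambda D\Psi_j$, and call the result $T$. Then
$T^*\omega_0$ has size at most $\delta=C(\kappa+\eta)$, and it is supported
in at most $N^2$ columns.

Write each such column $b$ as $\sum_l\alpha_l\wedge ds_l$, with
$|\alpha_l|\leq C\delta$. For each $(b,l)$ use a different pair $(y_i,t_i)$
on which $T$ vanishes, and add the components
$$dy_i=-\alpha_l/\sqrt\delta,\qquad dt_{ib}=\sqrt\delta\,ds_l.$$
The new map pulls $\omega_0$ back to zero.

Its $X$-component is invertible. By Lemma \ref{kron}, the pullback of
$\omega_0$ is therefore an invertible affine function of the $W$-component,
with bounds depending only on $\kappa$ and $R$. If $\eta$ is small enough,
the inverse function theorem gives a further change of size at most
$\sqrt\kappa$ in the $W$-component, after which $\omega$ pulls back to
zero. We have found $T_j$ with
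$$T_j^*\omega=0,\qquad |T_j-Da(c_j)|\leq C\sqrt\kappa .$$

Put $g_j(y)=U(c_j)\cdot(T_j(y-c_j),0)$. This map is $C$-Lipschitz for $d$,
and its $X$-component is $\kappa\Lambda\Psi_j(y)$. We claim that
\begin{equation}\label{close}
d(g_j(y),U(y))\leq\tau r_j\qquad\text{for }|y-c_j|\leq r_j/\tau .
\end{equation}
Indeed, the central component of $U(c_j)^{-1}U(y)$ is the integral of
$U^*\theta+\frac12\omega(a-a(c_j),da)$ along the segment from $c_j$ to $y$.
Use Lemma \ref{model} and Taylor's formula. The two components of
$g_j(y)^{-1}U(y)$ are then bounded by
$$C\tau^{-2}(\ell+\sqrt\kappa)\,r_j\qquad\text{and}\qquad
C\tau^{-3}\Big(\ell+\sqrt\kappa+\frac{\kappa+\eta}{\ell}\Big)r_j^2 .$$
So (\ref{close}) holds if $\ell$, and then $\kappa$ and $\eta$, are small.

\emph{The new map.} For $s\in\Omega$, let $D_{j(s)}$ be a nearest set
$D_j$, and let $\Delta(s)\leq C\ell\rho(s)$ be its distance from $s$.
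Define
$$u'(s)=g_{j(s)}(\phi(s))\quad\text{on }\Omega,\qquad
u'=u\quad\text{elsewhere}.$$
Assertions (2) and (3) are clear. Condition (a) holds because
$d(u',u)\leq C\rho$, and because $j(s)=j$ near $D_j$.

Let $\rho'$ be the distance to the complement of $\Omega'$ in the next
norm. The two norms differ by a factor of at most $R^k$, so
$R^{-k}\Delta\leq\rho'\leq R^k\Delta$ on $\Omega'$. With $j=j(s)$ we get
$$|\xi(u'(s))-\kappa\Lambda s|\leq\kappa|\Psi_j(\phi(s))-s|
\leq C\kappa\Delta(s)\leq\rho'(s),$$
since $\Psi_j\circ\phi$ is the identity on $D_j$ and $\kappa$ is small.
This is (c).

For (b), let $|s-s'|'\leq\rho'(s)/2$. Then
$|\hat s-\hat s'|\leq\rho'(s)/R$, and (\ref{gap}) gives
$$d\big(g_j(\phi(s)),g_j(\phi(s'))\big)\leq C\rho'(s)/R\leq\rho'(s)/2$$
once $R$ is large. This suffices if $j'=j(s')$ equals $j$. Otherwise
$$r_j/C\leq\Delta(s)+|s-s'|+\Delta(s')\leq CR^k\rho'(s).$$
Also $|s-s'|\leq CR^{2k}r_j$. For $\tau$ small in terms of $R$, we may
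therefore apply (\ref{close}) to both $j$ and $j'$ at $\phi(s')$. It gives
$$d\big(g_j(\phi(s')),g_{j'}(\phi(s'))\big)\leq C\tau r_j
\leq C\tau R^k\rho'(s)\leq\rho'(s)/2 .\qedhere$$
\end{proof}

\medskip
\centerline{\bf The limit}
\medskip

\begin{proposition}\label{bubble}
There are a linear map $T_0:\R^k\to\vo$ with $X$-component $\kappa x$, and
a non-zero, compactly supported Lipschitz map $v:\R^k\to\vo$ with zero
$X$-component, such that $T_0^*\omega=0$ and $(T_0+Dv)^*\omega=0$ almost
everywhere.
\end{proposition}
\begin{proof}
By Lemma \ref{kron} and the inverse function theorem, we obtain $T_0$, of
norm at most $C\sqrt\kappa$, by adding a small $W$-component to $\kappa x$.
Fix one of the norms and a small non-zero $w_0\in W$. Put
$\Omega_0=\{1<|s|<3\}$ and
$$u_0=(T_0x,0)\ \text{ for }|s|>2,\qquad
u_0=(w_0,0)\cdot(T_0x,0)\ \text{ for }|s|\leq2.$$
This is a rough solution. Lemma \ref{step} produces rough solutions
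$(\Omega_i,u_i)$, for the $k$ norms in cyclic order, with
$|\Omega_i|=2^{-i}|\Omega_0|$.

Let $a_i$ be the $\vo$-component of $u_i$ outside $\Omega_i$. On
$\Omega_i$, let it be the $\vo$-component of the smooth map given by Lemma
\ref{model}. Then $a_i$ is continuous. We claim that it is
$L_*$-Lipschitz in $x$, with $L_*=CR^k$ independent of $i$.

We use an elementary fact. Let a continuous map on an open set be locally
$L_*$-Lipschitz off a relatively closed set $E$, and let it agree on $E$
with a locally $L_*$-Lipschitz map. Then it is locally $L_*$-Lipschitz. To
see this, split a segment at its first and last points in $E$.

This fact applies to $a_0$ near each of the two components of the
complement of $\Omega_0$. Applied near each $D_j$, it shows that $a_{i+1}$
is locally $L_*$-Lipschitz on $\Omega_i$. Since $a_{i+1}=a_i$ outside
$\Omega_i$, the claim follows by induction.

The sequence $a_i$ is eventually constant at each point of a set of full
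measure. So it converges to a Lipschitz map $a$. Up to a null set, $\R^k$
is the union of the complement of $\Omega_0$ and the sets $D_j$ of all
generations. On these, $\xi=\kappa x$ and $Da^*\omega=0$. Take $v=a-T_0$.
It vanishes for $|s|\geq3$ and equals $w_0$ for $|s|\leq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Choose disjoint balls in $\R^k\setminus\Sigma$ such that every neighborhood
of a point of $\Sigma$ contains one of them. Add to $T_0$, in each ball, a
copy $r\,v((x-x_0)/r)$ of $v$ supported in that ball. The resulting map $a$
is Lipschitz, has $\xi=\kappa x$, and satisfies $a^*\omega=0$ almost
everywhere. The essential oscillation of $Da$ near each point of $\Sigma$
is at least that of $Dv$, which is positive.

The 1-form $\frac12\omega(a,da)$ is closed, so it equals $dz$ for a locally
Lipschitz $z$. The image of $(a,z)$ is the required graph.
\end{proof}

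\begin{remark}
Repeating $v$ periodically, at smaller and smaller scales, gives uniformly
Lipschitz solutions that converge to $T_0$ while their gradients do not
converge in measure. A single small copy of $v$ shows that closeness to
$T_0$, even in $W^{1,p}$ for $p<\infty$, gives no bound on the oscillation
of the gradient. So Theorem \ref{main} cannot be derived from compactness
of gradients, nor from an $\epsilon$-regularity theorem valid near all
elliptic planes.

The pair $(n,m)$ of $G$ satisfies (\ref{range}). By Theorem \ref{generic},
a generic perturbation of the distribution of $G$ has no Lipschitz
horizontal $k$-submanifolds on a dense open set, although all its tangent
groups still contain horizontal subgroups of dimension $k$.
\end{remark}

\begin{thebibliography}{KMSX}

\bibitem[A]{A} G. Alberti, \emph{A Lusin type theorem for gradients},
J. Funct. Anal. 100 (1991).

\bibitem[AM]{AM} G. Alberti and A. Massaccesi, \emph{On some geometric
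properties of currents and Frobenius theorem}, arXiv:1705.09938.

\bibitem[AMM]{AMM} G. Alberti, A. Massaccesi and A. Merlo, \emph{Tangency
sets of non-involutive distributions and unrectifiability in
Carnot--Carath\'eodory spaces}, arXiv:2503.01373.

\bibitem[AMS]{AMS} G. Alberti, A. Massaccesi and E. Stepanov, \emph{On the
geometric structure of currents tangent to smooth distributions},
arXiv:1907.07456.

\bibitem[BGH]{BGH} J. Buhler, R. Gupta and J. Harris, \emph{Isotropic
subspaces for skewforms and maximal abelian subgroups of $p$-groups},
J. Algebra 108 (1987).

\bibitem[GM]{GM} M. Giaquinta and L. Martinazzi, \emph{An introduction to
the regularity theory for elliptic systems, harmonic maps and minimal
graphs}, 2nd ed., Edizioni della Normale, 2012.

\bibitem[G]{G} M. Gromov, \emph{Carnot--Carath\'eodory spaces seen from
within}, in Sub-Riemannian geometry, Progr. Math. 144, Birkh\"auser, 1996.

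\bibitem[HL]{HL} R. Harvey and H. B. Lawson, \emph{Calibrated geometries},
Acta Math. 148 (1982).

\bibitem[HS]{HS} R. Harvey and B. Shiffman, \emph{A characterization of
holomorphic chains}, Ann. of Math. 99 (1974).

\bibitem[KLST]{KLST} A. Kaplan, F. Levstein, L. Saal and A. Tiraboschi,
\emph{Horizontal submanifolds of groups of Heisenberg type}, arXiv
preprint, September 2005.

\bibitem[Ki]{Ki} B. Kirchheim, \emph{Rigidity and geometry of
microstructures}, Lecture Note 16, MPI MIS Leipzig, 2003.

\bibitem[KMSX]{KMSX} B. Kleiner, S. M\"uller, L. Sz\'ekelyhidi Jr. and
X. Xie, \emph{Sobolev mappings of Euclidean space and product structure},
arXiv:2603.05979.

\bibitem[LO]{LO} H. B. Lawson and R. Osserman, \emph{Non-existence,
non-uniqueness and irregularity of solutions to the minimal surface
system}, Acta Math. 139 (1977).

\bibitem[LP]{LP} A. Lorent and G. Peng, \emph{Null Lagrangian measures in
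subspaces, compensated compactness and conservation laws},
arXiv:1801.02912.

\bibitem[MMM]{MMM} V. Magnani, J. Mal\'y and S. Mongodi, \emph{A low rank
property and nonexistence of higher-dimensional horizontal Sobolev sets},
J. Geom. Anal. 25 (2015).

\bibitem[MS]{MS} S. M\"uller and V. \v Sver\'ak, \emph{Convex integration
for Lipschitz mappings and counterexamples to regularity}, Ann. of Math.
157 (2003).

\bibitem[Pa]{Pa} P. Pansu, \emph{Submanifolds and differential forms on
Carnot manifolds, after M. Gromov and M. Rumin}, arXiv:1604.06333.

\bibitem[Pr]{Pr} D. Preiss, \emph{Differentiability of Lipschitz functions
on Banach spaces}, J. Funct. Anal. 91 (1990).

\bibitem[Sv]{Sv} V. \v Sver\'ak, \emph{On Tartar's conjecture}, Ann. Inst.
H. Poincar\'e Anal. Non Lin\'eaire 10 (1993).

\bibitem[Y]{Y} R. Young, \emph{Filling inequalities for nilpotent groups
through approximations}, Groups Geom. Dyn. 7 (2013).

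\end{thebibliography}

\end{document}
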